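\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1: }}{\hfill$\square$\medskip}
\numberwithin{equation}{section}

\begin{document}

\title{Global attraction to standing waves for 2D Schr\"odinger equations with
nonlinear boundary conditions.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The equation $i\partial_tu+\Delta u=0$ is studied outside finitely many
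analytic obstacles in the plane, with the boundary condition
$\partial_\nu u=f(|u|^2)u$, where $f$ is any non constant real polynomial.
Every solution which stays bounded in $H^1$ is shown to split, for large times,
into a standing wave, a free wave and a remainder which tends to zero in
$\dot H^s$, $0<s<1$. No smallness, symmetry, genericity or spectral condition
is assumed. This proves the conjectured global attraction to the set of
standing waves for this class of Schr\"odinger equations. The proof consists in
excluding the singularities of non radiating solutions at complex times.
\end{abstract}

\noindent\textit{keywords:} Global attractors, soliton resolution, nonlinear
boundary conditions, singular interactions.

\section{Introduction}

We study the large time behaviour of a Schr\"odinger field whose
self-interaction is concentrated on the boundary of some obstacles. Let
$\Omega\subset\R^2$ be the complement of finitely many disjoint compact sets,
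each one bounded by a regular real-analytic Jordan curve. Let
$\Gamma=\partial\Omega$, and let $\nu$ be the unit normal pointing into the
obstacles. The problem is
\begin{equation}\label{eq.main}
\left\{
\begin{array}{ll}
i\partial_tu+\Delta u=0&\text{in }\Omega,\\
\partial_\nu u=f(|u|^2)u&\text{on }\Gamma,
\end{array}
\right.
\end{equation}
where $f$ is a real polynomial of degree $n\geq1$. On a half-line, such
boundary conditions describe nonlinear point interactions \cite{AD,AT}; see
\cite{GS} for the half-space and further references. The plane is the largest
dimension in which all polynomials are subcritical for the energy.

Let $A$ be the operator $-\Delta$ with the Neumann condition and let
$\cH^s$ be the scale of spaces with norms $\|(1+A)^{s/2}\cdot\|_{L^2}$, so that
$\cH^s=H^s(\Omega)$ for $0\leq s\leq1$. The trace is compact from $H^1(\Omega)$
to every $L^r(\Gamma)$, $r<\infty$, and $p\mapsto p\,\delta_\Gamma$ is bounded
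from $L^2(\Gamma)$ to $\cH^{-3/4}$. By a \emph{bounded solution} on an interval
$I$ we mean a function $u\in L^\infty(I;H^1(\Omega))$ such that
\begin{equation}\label{eq.weak}
i\partial_tu=Au-p\,\delta_\Gamma,\qquad p=f(|q|^2)q,\qquad q=u|_\Gamma .
\end{equation}
It is Lipschitz in $\cH^{-1}$, hence continuous in $L^2$ and weakly continuous
in $H^1$. When the leading coefficient of $f$ is negative, every datum in
$H^1(\Omega)$ gives rise to a bounded solution on $\R$. Indeed, the Galerkin
approximations conserve the mass and the energy
$\int_\Omega|\nabla u|^2-\int_\Gamma F(|u|^2)$, where $F'=f$ and $F$ is bounded
above on $[0,\infty)$, and the compactness of the trace allows one to pass to
the limit. Uniqueness plays no role below. The \emph{standing waves} are the
solutions $e^{i\omega t}Q(x)$ with $\omega\geq0$, and their profiles form the
set
\[
\cS=\left\{Q\in H^1(\Omega)\;\middle|\;\Delta Q=\omega Q\text{ for some }
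\omega\geq0,\quad\partial_\nu Q=f(|Q|^2)Q\right\}.
\]
Two questions arise:
\begin{itemize}
\item are standing waves the only solutions which emit no radiation?
\item does every bounded solution approach $\cS$ as $t\to+\infty$, up to a free
wave?
\end{itemize}

A positive answer is expected for generic $U(1)$-invariant Hamiltonian
equations. This is the global attractor conjecture of A.~I.~Komech
\cite{KKsurvey}, a local form of the soliton resolution conjecture
\cite{Soffer}. Attraction to the set of standing waves was proved by
A.~I.~Komech and A.~A.~Komech for the Klein--Gordon equation with a polynomial
nonlinearity at one point \cite{KK07}. It was then obtained for mean field
interactions \cite{KK09} and for Dirac equations \cite{KopK}.

For Schr\"odinger equations which possess standing waves, the results known to
us are of three kinds. The first ones are perturbative: they concern data close
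to a standing wave \cite{BKKS}, or small data under a Fermi golden rule
hypothesis \cite{CM}. The second ones use a special structure, such as
integrability \cite{BJM}, or self-duality together with equivariance
\cite{KKO}. The third ones hold for large data and fairly general equations. Tao
\cite{Tao04,Tao08} and Liu and Soffer \cite{LS} split radial solutions into a
free wave and a localized or weakly localized part, but this part is not shown
to be a standing wave. We know of no Schr\"odinger equation with nontrivial
standing waves, apart from those with such a special structure, for which this
identification has been made for all bounded solutions.

A natural first attempt on \eqref{eq.main} is the method of \cite{KK07}. One
considers the limits of the time translates of $u$, and one shows that their
time spectrum avoids the frequencies which propagate. Write $\spec u$ for the
support of the Fourier transform $\int e^{-i\omega t}u(t)\,dt$. The method
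yields the next statement, which is checked in Appendix~\ref{se.free}.

\begin{proposition}\label{pr.limit}
Let $u$ be a bounded solution on $[0,\infty)$. Every sequence $t_k\to+\infty$
has a subsequence along which $u(t_k+t)\rightharpoonup u_\infty(t)$ in
$H^1(\Omega)$ for all $t\in\R$. The limit $u_\infty$ is a bounded solution on
$\R$, and $\spec u_\infty\subset[0,\infty)$.
\end{proposition}

For the Klein--Gordon and Dirac equations the corresponding spectrum is compact,
and the Titchmarsh convolution theorem reduces it to one point. That theorem
does not apply to a half-line. The difficulty is a real one: a linear delta
interaction with a suitable time-periodic strength has non radiating solutions
with infinitely many harmonics \cite{CCLR}. We prove that the nonlinear problem
has none.

\begin{theorem}\label{th.main}
Let $\Omega$ be as above and let $f$ be any non constant real polynomial.

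\noindent\textbf{1)} Every bounded solution on $\R$ with
$\spec u\subset[0,\infty)$ is a standing wave.

\noindent\textbf{2)} For every bounded solution $u$ on $[0,\infty)$ there are
$u_+\in H^1(\R^2)$ and families $Q(t)\in\cS$ and $\varepsilon(t)\in H^1(\R^2)$,
bounded in $H^1$, such that
\[
u(t)=Q(t)+e^{it\Delta}u_++\varepsilon(t)\quad\text{in }\Omega,\qquad
\lim_{t\to+\infty}\|\varepsilon(t)\|_{\dot H^s(\R^2)}=0\quad\text{for all }0<s<1 .
\]

\noindent\textbf{3)} In particular $u(t)-Q(t)$ tends to $0$ in $L^r(\Omega)$
for $2<r<\infty$, and in $H^s(\Omega\cap\{|x|<R\})$ for $s<1$ and $R>0$.
\end{theorem}

\begin{remark}
The set $\cS$ may be large. Outside the unit disc it contains the functions
$c\,e^{im\vartheta}K_m(\sqrt\omega\,r)/K_m(\sqrt\omega)$ such that
$f(|c|^2)=-\sqrt\omega K_m'(\sqrt\omega)/K_m(\sqrt\omega)$, and the last
quantity takes every value in $(|m|,\infty)$. If $f$ were a constant larger than
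$1$, a sum of modes with $m=0$ and $m=1$ would violate the theorem, so the
condition $n\geq1$ is necessary. The theorem also excludes breathers: a bounded
solution which is almost periodic in $L^2$ is a limit of its own translates,
hence a standing wave.
\end{remark}

\begin{remark}
As in the Klein--Gordon and Dirac results surveyed in \cite{KKsurvey}, the
attraction is to the set $\cS$. We do not prove convergence to a single orbit.
Nor do we treat the endpoints $s=0$ and $s=1$: the remainder might keep some
mass at vanishing frequencies, or some energy at diverging ones. Trapping
obstacles are allowed.
\end{remark}

Below, $D=\frac1i\partial_t$, and $e^{it\Delta}$ is the free group on $\R^2$.
For a holomorphic function $g$ of one or two variables we set
$g^*(t)=\overline{g(\bar t)}$ and
$g^*(t,\sigma)=\overline{g(\bar t,\bar\sigma)}$. A \emph{unit} is a holomorphic
function without zeros. We write $a\lesssim b$ when $a\leq Cb$, where $C$ may
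depend on $\Omega$, $f$ and $u$.

\section{Proof of Theorem~\ref{th.main}}

Most of the work concerns the first statement. We regard $V=f(|q|^2)$ as the
strength of a linear time-dependent interaction. It turns out to be meromorphic
in the complex time. We show that it has no poles, first moving ones and then
fixed ones, and this makes the spectrum compact.

\subsection{Preliminary remarks}\label{se.prel}

Until the end of Subsection~\ref{se.spec}, $u$ is a non zero bounded solution on
$\R$ with $\spec u\subset[0,\infty)$.

\begin{itemize}
\item By \eqref{eq.weak}, $\spec p\subset[0,\infty)$ too. With
$P_s(t)=\frac{s}{\pi(s^2+t^2)}$, the formulas $u(t+is)=(P_s*u)(t)$ and
$p(t+is)=(P_s*p)(t)$ define bounded holomorphic functions in the upper
half-plane. They still satisfy $i\partial_tu=Au-p\,\delta_\Gamma$.

\item For $\chi\in C_0^\infty(\R)$, the function $\chi(D)u$ solves the free
equation in $\R\times\Omega$. The domain $\Omega$ is connected, and only the
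covectors proportional to $dt$ are characteristic. Holmgren's theorem
\cite[Section~8.6]{Hor} thus gives, for any bounded solution on $\R$:

\textbf{(H)} \emph{If the restriction of $u$ to a non empty open subset of
$\Omega$, or that of $(q,p)$ to an arc of $\Gamma$, has its spectrum in a closed
set $J$, then $\spec u\subset J$.}

In particular $q$ does not vanish identically on any component of $\Gamma$.

\item Identify $\R^2$ with $\C$. A component of $\Gamma$ of length $L$ is
identified with $\R/L\Z$ by its clockwise arclength parametrization
$\gamma(\sigma)$. Neighbourhoods of $\Gamma$ are taken in the cylinders
$\C/L\Z$. The map $\gamma$ is holomorphic and injective in such a neighbourhood.
It sends $\{\im\sigma>0\}$ into $\Omega$ and $\{\im\sigma<0\}$ into the interior
$O$ of the corresponding obstacle.

\item Analyticity in $\sigma$ propagates in complex time:

\textbf{(P)} \emph{Let $g$ be holomorphic from a connected open set
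$\mathcal W\subset\C$ to $L^2(\Gamma)$, and real-analytic on
$\mathcal W'\times\Gamma$ for a non empty open $\mathcal W'\subset\mathcal W$.
Then $g$ is holomorphic near $\mathcal W\times\Gamma$.}

Indeed, the Fourier coefficients $g_k(t)$ on each component are holomorphic and
locally uniformly bounded, and they are $O(e^{-c|k|})$ on a disc. By the three
circles theorem they decay exponentially on each compact subset of $\mathcal W$.

\item We have $|X|\lesssim1+|f(X)|$ on $\C$, and $f$ is a covering over the
complement of its critical values. For large $|V|$ the roots of $f(X)=V$ are
given by a convergent series, evaluated at the $n$ values of $V^{1/n}$:
\begin{equation}\label{eq.roots}
X=g(V^{1/n}),\qquad g(\zeta)=c_1\zeta+c_0+c_{-1}\zeta^{-1}+\dots,\qquad c_1\neq0 .
\end{equation}
\end{itemize}

\subsection{Reduced equation and analyticity}\label{se.ana}

As is done for point interactions in \cite{AT} and \cite{HMN}, we turn the
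singular interaction into a fixed point equation with a weakly singular kernel
in time. Here the spectral condition lets us integrate along imaginary times.
The result is a convolution equation with analytic solutions, like those studied
for solitary waves in \cite{BL}.

\begin{proposition}\label{pr.ana}
There is $\alpha>0$ such that $u$ extends to $\Pi=\{\im t>-\alpha\}$ as a
bounded holomorphic function with values in $H^k(\Omega)$, for every $k$. Its
Cauchy data $q=u|_\Gamma$ and $p=\partial_\nu u$ are holomorphic near
$\Pi\times\Gamma$, and $p=f(qq^*)q$ for $|\im t|<\alpha$.
\end{proposition}

\begin{proof}
The map $G(v,\tilde v)=v+f(v\tilde v)v\,\delta_\Gamma$ is a continuous
polynomial from $H^1\times H^1$ to $\cH^{-3/4}$. For real $t$ and $s>0$,
\[
\partial_s\big[e^{-s(1+A)}u(t+is)\big]=-e^{-s(1+A)}\big(P_s*G(u,\bar u)\big)(t).
\]
Therefore
\begin{equation}\label{eq.red}
u=\int_0^\infty e^{-s(1+A)}P_s*G(u,\bar u)\,ds,\qquad
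\|e^{-s(1+A)}\|_{\cH^{-3/4}\to H^1}\lesssim s^{-7/8}e^{-s/2}.
\end{equation}
Let $h$ be the contribution of $s>2\alpha$. We have
$|P_s(t)|\leq\frac43P_s(\re t)$ for $|\im t|\leq s/2$. Hence $h$ is holomorphic
in the strip $S_\alpha=\{|\im t|<\alpha\}$, with $\|h(t)\|_{H^1}\leq M$ and $M$
independent of $\alpha$. We take also $M\geq\sup_\R\|u\|_{H^1}$. Consider the map
\[
v\longmapsto h+\int_0^{2\alpha}e^{-s(1+A)}P_s*G(v,v^*)\,ds,
\]
the convolution being taken along horizontal lines. On the ball of radius $2M$,
the integral term has size and Lipschitz constant $O(\alpha^{1/8})$. This is
true in $L^\infty(\R;H^1)$, and also in the space of bounded holomorphic
functions from $S_\alpha$ to $H^1$. For small $\alpha$ the map is thus a
contraction of both balls. Its holomorphic fixed point coincides with $u$ on
$\R$, by \eqref{eq.red} and uniqueness.

In the strip we now have $\Delta u=Du$ and $\partial_\nu u=f(qq^*)q$, and $Du$ is
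controlled by $u$ through Cauchy's inequality. The regularity of the Neumann
problem first gives $u\in H^{5/4}(\Omega)$. Since $H^s(\Gamma)$ is an algebra
for $s>1/2$, each further step gains one derivative. After halving $\alpha$, $u$
is bounded in every $H^k$ on $S_\alpha$, hence on $\Pi$ by the Poisson formula.

Finally, as functions of the four real variables $(\re t,\im t,x)$, the pair
$(u,u^*)$ solves in $S_\alpha\times\Omega$ the system
\[
(\Delta_t+\Delta_x)u=-i\partial_{\re t}u,\qquad
(\Delta_t+\Delta_x)u^*=i\partial_{\re t}u^*,
\]
with $\partial_\nu(u,u^*)=f(uu^*)\,(u,u^*)$ on $S_\alpha\times\Gamma$. Morrey's
theorem \cite[Section~6.8]{Mor} states that a smooth solution of an analytic
elliptic system, with analytic complementing conditions on an analytic part of
the boundary, is analytic up to that part. The principal part here is the
Neumann problem for the Laplacian, so the theorem applies. Thus $q$ and $p$ are
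real-analytic on $S_\alpha\times\Gamma$, and (P) concludes.
\end{proof}

\subsection{Continuation to the lower half-plane}\label{se.cont}

Near $\{\im t<\alpha\}\times\Gamma$, define the meromorphic function
\[
V=p^*/q^* .
\]
It equals $f(qq^*)$ near $S_\alpha\times\Gamma$. This continuation by reflection
is a pseudocontinuation in the sense of \cite{DSS}; a related condition governs
the linear problem of \cite{CCLR}. Let $Z$ be the polar curve of $V$. The points
of $Z$ with $\sigma$ real are called \emph{real poles}. Set
\[
\Sigma=\{t\mid(t,\sigma)\in Z\text{ for some }\sigma\in\Gamma\},\qquad
\cU=\{t\in\C\mid t+is\notin\Sigma\text{ for all }s\geq0\}.
\]
The set $\Sigma$ is closed and contained in $\{\im t\leq-\alpha\}$. Hence $\cU$
is open and connected, and it contains $\Pi$.

\begin{proposition}\label{pr.cont}
The solution $u$ extends holomorphically to $\cU$, with values in every
$H^k(\Omega)$. It is real-analytic in $\cU\times\Omega$ and solves
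$\Delta u=Du$. Its Cauchy data are holomorphic near $\cU\times\Gamma$ and, for
$t\in\cU$ with $\im t<\alpha$,
\begin{equation}\label{eq.alg}
p=Vq,\qquad f(qq^*)=V .
\end{equation}
\end{proposition}

\begin{proof}
For $\tau\in S_\alpha$, and as long as $\tau-is\in\cU$, consider the linear heat
equation
\[
v(s)=e^{-sA}u(\tau)+\int_0^se^{-(s-s')A}\big[V(\tau-is')v(s')\,\delta_\Gamma\big]ds' .
\]
It is a Volterra equation in $H^1$ whose kernel is locally $O((s-s')^{-7/8})$.
Its unique continuous solution is given by the Neumann series, and it is
holomorphic in $\tau$. By uniqueness, it equals $u(\tau-is)$ while
$\tau-is\in S_\alpha$, and it depends only on $\tau-is$ afterwards. This defines
the holomorphic extension, which solves $\Delta u=Du$ and $\partial_\nu u=Vu$.
Elliptic regularity gives smoothness as before. The linear elliptic equation in
four variables gives analyticity in $\cU\times\Omega$, and (P) applies to $q$
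and $p$. The identity $f(qq^*)=V$ persists by analytic continuation from the
strip.
\end{proof}

A real pole $(t_0,\sigma_0)$ is called \emph{regular} if, near it, the zero set
of $p^*q^*$ is a holomorphic graph $\sigma=\phi(t)$ with $\phi'(t_0)\neq0$.

\begin{lemma}\label{le.poles}
The times of the non regular real poles form a locally finite set $E$. If there
is no regular real pole, then $Z$ coincides with $\{t=t_0\}$ near every real
pole $(t_0,\sigma_0)$.
\end{lemma}

\begin{proof}
Near a real pole $(t_0,\sigma_0)$, the curve $\{p^*q^*=0\}$ is a finite union of
branches which meet only at that point, and $Z$ is the union of some of them.
Each branch has a holomorphic parametrization $(t(\zeta),\sigma(\zeta))$. On a
branch of $Z$, $\sigma$ is not constant. Otherwise the analytic set $Z$ would
contain $\{\im t<\alpha\}\times\{\sigma_0\}$, whereas $V$ has no real pole at
real times. So a branch of $Z$ is either $\{t=t_0\}$, or one on which both
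coordinates are non constant. In the second case it contains other real poles
arbitrarily close to $(t_0,\sigma_0)$, since $\sigma(\zeta)$ is an open map, and
those close enough are regular. Both claims follow, the first one by compactness
of $\Gamma$.
\end{proof}

\subsection{Absence of moving poles}\label{se.moving}

We use the complex characteristic coordinates of Vekua \cite{Vek} and Lewy
\cite{Lewy}, and an expansion at the singular manifold of the kind used in the
Painlev\'e test \cite{WTC}.

\begin{proposition}\label{pr.moving}
There is no regular real pole $(t_0,\sigma_0)$ with $t_0$ in the closure of
$\cU$.
\end{proposition}

\begin{proof}
Suppose that there is one. Take a small disc $B$ of centre $\sigma_0$ and radius
$4r$, and then a small disc $B'$ of centre $t_0$ on which $|\phi-\sigma_0|<r$.
We can arrange that, near the closure of $B'\times B$,
\begin{equation}\label{eq.units}
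q^*=(\sigma-\phi(t))^k\times\text{unit},\qquad
V=(\sigma-\phi(t))^{-\ell}\times\text{unit},\qquad k,\ell\geq1,
\end{equation}
and that $|V|$ is large enough for \eqref{eq.roots}. Fix $t_1\in\cU\cap B'$.
Since $t_1\notin\Sigma$, the number $\phi_1=\phi(t_1)$ is not real. The
reflection $x\mapsto\bar x$, with the parametrization $\gamma^*(-\sigma)$,
changes $\phi$ into $-\phi$. So we may assume that $\im\phi_1>0$.

By \eqref{eq.alg}, near $\{t_1\}\times(B\cap\R)$ and for one choice of the root,
\begin{equation}\label{eq.qp}
q=g(V^{1/n})/q^*,\qquad p=Vq .
\end{equation}
These formulas continue $q$ and $p$ along all paths in
$Y=\{(t,\sigma)\in B'\times B\mid\sigma\neq\phi(t)\}$. The continued functions
return to their values after $n$ turns around $\phi(t)$. They are
$O(|\sigma-\phi(t)|^{-K})$ for some $K$, and $|q|\to\infty$ when
$\sigma-\phi(t)\to0$.

Put $z=\gamma(\xi)$ and $w=\gamma^*(\eta)$. By Lemma~\ref{le.riemann}, the
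complexification of $u$ near the boundary is
\begin{equation}\label{eq.U}
U(t,\xi,\eta)=\frac{q(t,\xi)+q(t,\eta)}2+\frac i2\int_\eta^\xi
\kappa(t,\sigma;z,w)\,d\sigma .
\end{equation}
The integrand $\kappa$, defined in \eqref{eq.kappa}, is linear in the germs of
$q,p$ at $(t,\sigma)$ and entire in $(z,w)$. Hence \eqref{eq.U} continues $U$
along all paths with $(t,\xi)\in Y$ and $(t,\eta)\in Y$. The fundamental group
of this set is $\Z^2$, generated by a turn of $\xi$ and a turn of $\eta$ around
$\phi(t)$. Every branch satisfies
\begin{equation}\label{eq.Ueq}
4\partial_z\partial_wU=DU,\qquad
i(\partial_\eta-\partial_\xi)U=VU\quad\text{on }\{\xi=\eta\}.
\end{equation}

\textbf{a)} \emph{$U$ is holomorphic across $\{\xi=\phi(t)\}$.} Let $\xi$ move
vertically from $\re\phi_1$ to $\phi_1$. After the starting point,
$\gamma(\xi)$ lies in $\Omega$, where $u$ is real-analytic. The
complexifications of $u(t,\gamma(\xi))$ therefore continue $U$ along the path
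$(t_1,\xi,\bar\xi)$, end point included. So one branch of $U$ is holomorphic in
a full neighbourhood of $(t_1,\phi_1,\bar\phi_1)$, where $\bar\phi_1\neq\phi_1$.
By the identity theorem, a turn of $\xi$ leaves every branch unchanged, and the
Laurent coefficients of negative order in $\xi-\phi(t)$ vanish identically.

A turn of $\eta$ thus has the same effect as a simultaneous turn of $\xi=\eta$:
it replaces $(q,p)$ in \eqref{eq.U} by their continuations. In particular $n$
turns of $\eta$ leave $U$ unchanged.

\textbf{b)} \emph{Expansion at $\{\eta=\phi(t)\}$.} Let $t$ be close to $t_0$,
$|\xi-\sigma_0|=3r$ and $|\eta-\phi(t)|<r$. Integrate in \eqref{eq.U} along an
arc of the circle of centre $\phi(t)$ through $\eta$, and then along a radius.
On this path $d=|\sigma-\phi(t)|$ is at least $|\eta-\phi(t)|$, so that
\[
\rho=(z-\gamma(\sigma))(w-\gamma^*(\sigma))=O(d).
\]
Moreover $q(\cdot,\sigma)$ and $p(\cdot,\sigma)$ are holomorphic and $O(d^{-K})$
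on a disc of centre $t$ and radius comparable to $d$. By \eqref{eq.Rbound},
$\kappa=O(d^{-K-1})$. Hence $|U|\lesssim|\eta-\phi(t)|^{-K-1}$, and this bound
extends to $|\xi-\sigma_0|\leq3r$ by a) and the maximum principle. Set
$W(t)=\gamma^*(\phi(t))$. Near $(t_0,\sigma_0,\sigma_0)$ we obtain a convergent
expansion
\[
U=e^{iW'(t)z/4}\sum_{\beta\in\frac1n\Z,\ \beta\geq-K-1}b_\beta(t,z)\,(w-W(t))^\beta ,
\]
with holomorphic coefficients. The first equation in \eqref{eq.Ueq} becomes
\begin{equation}\label{eq.rec}
4\beta\,\partial_zb_\beta=\Big(D+\tfrac14W''(t)\,z\Big)b_{\beta-1}.
\end{equation}

Group the terms according to the class of $\beta$ modulo $\Z$. Each of these $n$
components is a linear combination of the branches of $U$, so it satisfies
\eqref{eq.Ueq}. Call a component \emph{singular} if it is not zero and its least
exponent $\beta$ is not a non negative integer. Then \eqref{eq.rec} shows that
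$b_\beta$ depends on $t$ only. Wherever $b_\beta(t)\neq0$, the boundary condition
in \eqref{eq.Ueq} gives
\[
\lim_{\sigma\to\phi(t)}(\sigma-\phi(t))\,V(t,\sigma)=i\beta .
\]
Thus $V$ determines $\beta$. Since $q$ is unbounded, we conclude that
\emph{exactly one component is singular, and that $\ell=1$}.

\textbf{c)} \emph{The case $n=1$.} The exponents are integers, and the least one
is $-m<0$. By \eqref{eq.rec} and induction, $b_{-m},\dots,b_{-1}$ are
polynomials in $z$. Suppose that $W''\not\equiv0$. The operator
$D+\frac14W''z$ then raises the degree in $z$, so it is injective on
polynomials. Equation \eqref{eq.rec} with $\beta=0,-1,\dots,1-m$ gives in turn
$b_{-1}=0$, \dots, $b_{-m}=0$, which is false. Therefore $W(t)=W_0+W_1t$, and
$W_1\neq0$ because $\phi'(t_0)\neq0$.

Put $\tau(\sigma)=(\gamma^*(\sigma)-W_0)/W_1$. The closed real-analytic curve
$(\tau(\sigma),\sigma)$, $\sigma\in\R/L\Z$, has an arc in the analytic set $Z$,
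and the set of real poles is closed. So the whole curve lies in $Z$.
Consequently $\Sigma$ contains the Jordan curve $\tau(\R)$, whose interior is
$\{t\mid\overline{W_0+W_1t}\in O\}$. But $\im\bar\phi_1<0$, so that
$\overline{W(t_1)}=\gamma(\bar\phi_1)\in O$. Thus $t_1$ is inside this curve, and
the vertical half-line above $t_1$ meets $\Sigma$. This contradicts $t_1\in\cU$.

\textbf{d)} \emph{The case $n\geq2$.} By \eqref{eq.units} and \eqref{eq.qp}, with
$\ell=1$, the leading exponent of $q$ is $-k-\frac1n$. The component of this
class is singular, so the other non integer components vanish. The trace of the
integer component on $\{\xi=\eta\}$ is the mean of the $n$ branches of $q$. It
equals $c/q^*$, where $c$ is the mean of the roots of $f(X)=V$, a constant
because $n\geq2$. This component is not singular, hence it is bounded, and
\eqref{eq.units} forces $c=0$. Its Cauchy data vanish, so it vanishes too. It
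follows that a positive turn around $\phi(t)$ multiplies $q$ and $p$ by
$\lambda=e^{-2i\pi/n}\neq1$, and that a positive turn of $\eta$ multiplies $U$ by
$\lambda$.

Take $(t,\xi,\eta)$ near $(t_1,\sigma_0,\sigma_0)$ and let $\xi$ make one turn in
\eqref{eq.U}. By a),
\[
U=\frac{\lambda q(t,\xi)+q(t,\eta)}2+\frac i2\oint\kappa\,d\sigma
+\lambda\,\frac i2\int_\eta^\xi\kappa\,d\sigma,
\]
where the loop is based at $\eta$. Subtracting $\lambda$ times \eqref{eq.U}, we
get
\[
U=\frac{q(t,\eta)}2+\frac i{2(1-\lambda)}\oint\kappa(t,\sigma;z,w)\,d\sigma .
\]
The right-hand side is an entire function of $z=\gamma(\xi)$.

Now regard \eqref{eq.U} as an analytic function on $\cU\times\R^2$. By the last
formula and the identity theorem it is $L$-periodic in $\xi$. It is invariant
under $(\xi,\eta)\mapsto(\xi+L,\eta+L)$, so it is $L$-periodic in $\eta$ as
well. For $j\geq0$ consider the moments
\[
M_j(t,\xi)=\int_0^LU(t,\xi,\eta)\,\gamma^*(\eta)^j\,d\gamma^*(\eta).
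\]
The equation $DU=4\partial_z\partial_wU$ and an integration by parts give
$DM_0=0$ and $DM_j=-4j\,\partial_zM_{j-1}$. So each $M_j$ is a polynomial in $t$.
It is bounded for real $t$, by \eqref{eq.Rbound} and Proposition~\ref{pr.ana},
hence it does not depend on $t$.

All the moments of $\partial_tU(t,\xi,\cdot)$ therefore vanish. Its Cauchy
integral in the variable $w$ is then zero outside the curve $\gamma^*(\R)$, so
$\partial_tU$ extends holomorphically in $w$ to the interior of this curve. In
particular, for real $\xi$, it is a single-valued holomorphic function of $\eta$
in $B\cap\{\im\eta>0\}$. This set contains $\phi(t)$ when $t$ is near $t_1$,
while a turn of $\eta$ multiplies $\partial_tU$ by $\lambda\neq1$. Hence
$\partial_tU=0$, and $q$ does not depend on $t$. This is impossible, since
$|q(t,\sigma_0)|\to\infty$ as $t\to t_0$.
\end{proof}

\subsection{Absence of fixed poles}\label{se.fixed}

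\begin{proposition}\label{pr.fixed}
The set $\Sigma$ is empty.
\end{proposition}

\begin{proof}
If a vertical line meets $\Sigma$, the highest point of the intersection is in
the closure of $\cU$. By Proposition~\ref{pr.moving} it belongs to the set $E$ of
Lemma~\ref{le.poles}. So all vertical lines but countably many lie in $\cU$, and
$\cU$ is dense. By Proposition~\ref{pr.moving} again, there is no regular real
pole at all. Thus $Z$ is of the form $\{t=t_0\}$ near each real pole.

Suppose that $\Sigma\neq\emptyset$, and let $t_0\in\Sigma$ be highest on its
vertical line. For small $s>0$, denote by $u_s,q_s,p_s$ the values at
$t_0+is\in\cU$. They solve the heat equation $-\partial_su_s=\Delta u_s$.

\textbf{a)} \emph{A polynomial bound.} On a given component of $\Gamma$, set
$H=q^*\prod_c(p^*-cq^*)$. The product runs over the critical values $c$ of $f$,
and it is omitted if $V$ is constant on this component. Then $H\not\equiv0$. By
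the theorems of Weierstrass and Puiseux, for small $s$ and in a fixed
neighbourhood of the component,
\[
|H(t_0+is,\sigma)|\gtrsim s^{j}\prod_{l=1}^m\operatorname{dist}(\sigma,\sigma_l(s)),
\]
where the $\sigma_l(s)$ are convergent series in a fractional power of $s$.
Choose $N\geq1$ such that, for small $s$, each $|\im\sigma_l(s)|$ is either
identically zero or at least $2s^N$. On the two annuli $0<|\im\sigma|<2s^N$, the
function $q^*$ does not vanish, and $V$ is constant or avoids the critical
values. The root $qq^*$ of $f(X)=V$, which is holomorphic near the real axis,
therefore continues to these annuli. So $q_s$ is holomorphic for
$|\im\sigma|<2s^N$. For $|\im\sigma|=s^N$, the quantity $1/|q^*|\lesssim1/|H|$ is
bounded by a power of $1/s$, and
\begin{equation}\label{eq.qbound}
|q|\,|q^*|^2\lesssim(1+|V|)\,|q^*|=|q^*|+|p^*| .
\end{equation}
The maximum principle in $\sigma$ gives
$\|q_s\|_{L^\infty(\Gamma)}\lesssim s^{-K}$ for some $K>0$. The maximum principle
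for the heat equation then gives $\|u_s\|_{L^\infty(\Omega)}\lesssim s^{-K}$.

\textbf{b)} \emph{A sharp local bound.} Choose a real pole $(t_0,\sigma_1)$ near
which $p^*q^*$ vanishes only on $\{t=t_0\}$. There, $q^*$ and $V$ are
$(t-t_0)^k$ and $(t-t_0)^{-\ell}$ times units, with $k,\ell\geq1$. By
\eqref{eq.roots} and \eqref{eq.alg}, uniformly on an arc $I$ around
$x_1=\gamma(\sigma_1)$,
\begin{equation}\label{eq.fixed}
|q_s|\lesssim s^{-\mu},\qquad p_s=s^{-\mu-\ell}\,(b+o(1)),\qquad\mu=k+\ell/n,
\end{equation}
where $b$ is continuous and has no zeros. Take a closed ball $\mathcal B$ of
centre $x_1$ and radius $r$ with $\mathcal B\cap\Gamma\subset I$, and put
\[
d(x)=r^2-|x-x_1|^2,\qquad\Psi=s^{-\mu}+(\Lambda s+d^2)^{-K}.
\]
In $\mathcal B$ we have
$\Delta(\Lambda s+d^2)^{-K}\leq C(\Lambda s+d^2)^{-K-1}$, with $C$ independent of
$\Lambda>0$. Hence $-\partial_s\Psi\geq\Delta\Psi$ when $\Lambda$ is large. By a)
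and \eqref{eq.fixed}, $|u_s|\lesssim\Psi$ on the boundary of
$\Omega\cap\mathcal B$, and also in this set at one fixed small time $s_1$. The
maximum principle gives $|u_s|\lesssim\Psi$ for all $s\leq s_1$. Thus
$|u_s|\lesssim s^{-\mu}$ for $|x-x_1|<r/2$.

\textbf{c)} For $\psi\in C_0^\infty(\{|x-x_1|<r/2\})$, Green's formula reads
\[
\int_\Gamma p_s\psi=-\partial_s\int_\Omega u_s\psi-\int_\Omega u_s\Delta\psi
+\int_\Gamma q_s\,\partial_\nu\psi .
\]
Integrate over $[s,2s]$, multiply by $s^{\mu+\ell-1}$ and let $s\to0$. Since
$\ell\geq1$, we obtain $|\int_\Gamma b\,\psi|\leq C\|\psi\|_{L^1(\Omega)}$, with
$C$ independent of $\psi$. This is absurd, because $\|\psi\|_{L^1(\Omega)}$ can
be made arbitrarily small without changing $\psi|_\Gamma$.
\end{proof}

\subsection{Spectrum of $u$}\label{se.spec}

We can now use the Titchmarsh theorem as in \cite{KK07}, with an additional
localization on $\Gamma$. The theorem says that, for compactly supported
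distributions, the convex hull of the support of a convolution is the sum of the
convex hulls of the supports \cite[Theorem~4.3.3]{Hor}.

\medskip
\begin{proof}[Proof of Theorem~\ref{th.main}-1)]
By Proposition~\ref{pr.fixed}, $\cU=\C$. Fix $\sigma\in\Gamma$ with
$q(\cdot,\sigma)\not\equiv0$. This function is entire, and it is bounded in the
upper half-plane. By \eqref{eq.qbound}, $q\,(q^*)^2$ is bounded in the lower
half-plane, as is $q^*$. Krein's theorem \cite[Lecture~16]{Levin} states that an
entire function which is a quotient of bounded holomorphic functions in each of
the two half-planes has exponential type. By the Paley--Wiener--Schwartz theorem,
$\spec q(\cdot,\sigma)$ is therefore compact. Let $[a,b]\subset[0,\infty)$ be its
convex hull, and let $l=b-a$. The spectrum of $|q|^{2j}q$ has the convex hull
$[a-jl,b+jl]$. Hence
\begin{equation}\label{eq.titch}
\spec q(\cdot,\sigma)\cup\spec p(\cdot,\sigma)\subset[a-nl,\,b+nl],\qquad
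b+nl\in\spec u .
\end{equation}
For the last assertion, note that $b+nl$ belongs to $\spec p(\cdot,\sigma)$ if
$l>0$, and to $\spec q(\cdot,\sigma)$ if $l=0$.

The closed sets $\{\sigma\mid\spec q(\cdot,\sigma)\subset[0,N]\}$,
$N\in\mathbb N$, cover $\Gamma$. By Baire's theorem one of them contains an arc.
Then \eqref{eq.titch} and (H) show that $\spec u$ is compact. Let $\omega$ be its
maximum. If $\omega=0$, then $\spec u=\{0\}$. Otherwise, let $0<\epsilon<\omega$
and consider the open set
\[
I_\epsilon=\{\sigma\in\Gamma\mid\spec q(\cdot,\sigma)\text{ meets }
(\omega-\epsilon,\infty)\}.
\]
Suppose that it is empty. For $\chi\in C_0^\infty((\omega-\epsilon,\infty))$, the
function $\chi(D)u$ is then a finite energy solution of the linear Dirichlet
problem. Its spectrum lies in $(-\infty,0]$, so it vanishes, which contradicts
$\omega\in\spec u$. Thus $I_\epsilon$ contains an arc. On this arc
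$b>\omega-\epsilon$, hence $nl<\epsilon$ by \eqref{eq.titch}, and
$a-nl>\omega-3\epsilon$. By (H), $\spec u\subset[\omega-3\epsilon,\omega]$.

In both cases $\spec u=\{\omega\}$. Since $u$ is bounded, $u=e^{i\omega t}Q$.
\end{proof}

\subsection{Asymptotics of $u$}\label{se.asym}

From now on $u$ is a bounded solution on $[0,\infty)$. Let
$\theta\in C^\infty(\R^2)$ vanish near the obstacles and equal $1$ for
$|x|\geq r_0$. Then $v=\theta u$ satisfies
\begin{equation}\label{eq.source}
\begin{gathered}
i\partial_tv+\Delta v=g,\qquad\operatorname{supp}g(t)\subset\{|x|\leq r_0\},\\
v\in L^\infty(\R_+;H^1(\R^2)),\qquad g\in L^\infty(\R_+;L^2(\R^2)).
\end{gathered}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th.main}-2) and 3)]
Let $\mathcal A$ be the set of weak limit points of $u(t)$ in $H^1(\Omega)$ as
$t\to+\infty$. It is bounded, and $\mathcal A\subset\cS$ by
Proposition~\ref{pr.limit} and the first statement. Let $u_+$ be given by
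Lemma~\ref{le.free}-2), and let $\mathcal E:H^1(\Omega)\to H^1(\R^2)$ be a
bounded extension operator. Set
\[
\varepsilon(t,Q)=\mathcal E(u(t)-Q)-e^{it\Delta}u_+
=\big[v(t)-e^{it\Delta}u_+-\theta Q\big]+(1-\theta)\,\mathcal E(u(t)-Q).
\]
Every sequence $t_k\to+\infty$ has a subsequence with
$u(t_k)\rightharpoonup Q\in\mathcal A$. Along it, the bracket tends to $0$ in
$\dot H^{1/2}$ by Lemma~\ref{le.free}-2), and so does the last term by Rellich's
theorem. Therefore
$\inf_{Q\in\mathcal A}\|\varepsilon(t,Q)\|_{\dot H^{1/2}}\to0$. Choose
$Q(t)\in\mathcal A$ which attains this infimum up to $e^{-t}$. The family
$\varepsilon(t)=\varepsilon(t,Q(t))$ is bounded in $H^1$, and interpolation gives
the second statement.

The third one follows from the embedding $\dot H^s\subset L^{2/(1-s)}$, from the
decay of $e^{it\Delta}u_+$ in $L^r$ for $2<r<\infty$, and from interpolation with
the $H^1$ bound on bounded sets.
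\end{proof}

\appendix

\section{Riemann's formula}\label{se.riemann}

We adapt the classical Riemann function $I_0(\sqrt{\omega\rho})$ of
$\Delta-\omega$ (see \cite{Vek}) by replacing $\omega$ with $D$. For
$\rho\in\C$, set
\[
R(\rho)=\sum_{k\geq0}\frac{(\rho D/4)^k}{k!^2},\qquad\text{so that}\quad
R'+\rho R''=\tfrac14DR .
\]
If $h$ is holomorphic and $|h|\leq M$ on the disc of centre $t$ and radius $d$,
Cauchy's inequalities give
\begin{equation}\label{eq.Rbound}
|R(\rho)h(t)|\leq Me^{|\rho|/4d},\qquad
|R'(\rho)h(t)|\leq\frac M{4d}\,e^{|\rho|/4d}.
\end{equation}
So these operators act on holomorphic germs, and they are entire in $\rho$. With
$\rho=(z-\gamma(\sigma))(w-\gamma^*(\sigma))$, define
\begin{equation}\label{eq.kappa}
\kappa(t,\sigma;z,w)=R(\rho)p
-i\big[\gamma'(\sigma)(w-\gamma^*(\sigma))-{\gamma^*}'(\sigma)(z-\gamma(\sigma))\big]R'(\rho)q,
\end{equation}
where the right-hand side is evaluated at $(t,\sigma)$.

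\begin{lemma}\label{le.riemann}
Let $u$ be as in Proposition~\ref{pr.cont} and fix a component of $\Gamma$. With
$z=\gamma(\xi)$ and $w=\gamma^*(\eta)$, formula \eqref{eq.U} defines a
holomorphic solution of $4\partial_z\partial_wU=DU$ near $\cU\times\R^2$. On
$\{\xi=\eta\}$ one has $U=q$ and $i(\partial_\eta-\partial_\xi)U=p$. Moreover
$U(t,\xi,\bar\xi)=u(t,\gamma(\xi))$ for small $\im\xi\geq0$, locally uniformly in
$t\in\cU$.
\end{lemma}

\begin{proof}
The real plane is $\{\eta=\bar\xi\}$. There $\Delta=4\partial_z\partial_w$, and
$\partial_\nu=i(\partial_\eta-\partial_\xi)$ on $\Gamma$. The surface
$\{\xi=\eta\}$ is not characteristic. Near each point $(t,\sigma,\sigma)$, the
Cauchy--Kovalevskaya theorem gives a holomorphic solution $U$ with the stated
data. It agrees with $u$ on the side of $\Omega$ by Holmgren's theorem.

Fix $(\xi,\eta)$ and let $R=R\big((z-\gamma(\xi'))(w-\gamma^*(\eta'))\big)$. As a
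function of $(\xi',\eta')$, it solves the same equation as $U$, and it commutes
with $D$. Hence the form
\[
(R\,U_{\xi'}-R_{\xi'}U)\,d\xi'-(R\,U_{\eta'}-R_{\eta'}U)\,d\eta'
\]
is closed. Integrate it around the triangle with vertices $(\eta,\eta)$,
$(\xi,\xi)$ and $(\xi,\eta)$. The first side contributes
$i\int_\eta^\xi\kappa\,d\sigma$. On the two other sides $R$ is the identity, and
they contribute $q(t,\xi)-U(t,\xi,\eta)$ and $q(t,\eta)-U(t,\xi,\eta)$. This
proves \eqref{eq.U} near the diagonal. The right-hand side of \eqref{eq.U} is
holomorphic near $\cU\times\R^2$, and it solves the equation there by analytic
continuation.
\end{proof}

\section{Free evolution with a localized source}\label{se.free}

The first part of the next lemma adapts the absolute continuity argument of
\cite{KK07}. The second part uses incoming and outgoing waves as in
\cite{Tao04}.

\begin{lemma}\label{le.free}
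Let $v$ satisfy \eqref{eq.source}.
\begin{enumerate}
\item Let $\varphi=\varphi_0(r)e^{im\vartheta}$ with
$\varphi_0\in C_0^\infty((r_0,\infty))$, and put
$h(t)=1_{t\geq0}\langle v(t)-e^{it\Delta}v(0),\varphi\rangle$. Then
$\chi(D)h(t)\to0$ as $t\to+\infty$, for every $\chi\in C_0^\infty((-\infty,0))$.
\item The function $e^{-it\Delta}v(t)$ has a weak limit $u_+$ in $H^1(\R^2)$. If
$t_k\to+\infty$ and $v(t_k)\rightharpoonup v_\infty$, then
$v(t_k)-e^{it_k\Delta}u_+\to v_\infty$ in $\dot H^s$ for $0<s<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{1)} The function $v_1=1_{t\geq0}(v-e^{it\Delta}v(0))$ is bounded in
$L^2$. Its Fourier transform in time is holomorphic for $\im\omega<0$, and
Plancherel's formula gives
\[
\int_\R\|\widehat v_1(\tau-i\epsilon)\|_{L^2}^2\,d\tau\lesssim\epsilon^{-1}.
\]
For $r>r_0$ we have $(\Delta-\omega)\widehat v_1=0$. The $m$-th angular mode of
$\widehat v_1(\omega)$ is thus $c(\omega)K_m(\sqrt\omega\,r)$, with
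$\re\sqrt\omega>0$. Let $\omega=\tau-i\epsilon$, with $\tau$ in a compact set
$J\subset(-\infty,0)$ and $\epsilon$ small. Then $\re\sqrt\omega=O(\epsilon)$,
and the asymptotics $K_m(\zeta)\sim(\pi/2\zeta)^{1/2}e^{-\zeta}$ give
\[
\int_{r_0}^\infty|K_m(\sqrt\omega\,r)|^2\,r\,dr\geq c_{J,m}\,\epsilon^{-1}.
\]
Therefore $c(\cdot-i\epsilon)$, and with it $\widehat h(\cdot-i\epsilon)$, is
bounded in $L^2(J)$ as $\epsilon\to0$. So $\chi\widehat h\in L^1$, and the
Riemann--Lebesgue lemma applies.

\textbf{2)} Let $\varphi$ have its Fourier transform in
$C_0^\infty(\R^2\setminus\{0\})$. The derivative of
$\langle v(t),e^{it\Delta}\varphi\rangle$ has modulus
$|\langle g(t),e^{it\Delta}\varphi\rangle|$, which is integrable by non
stationary phase. Such $\varphi$ are dense, so the weak limit $u_+$ exists. The
function $y(t)=v(t)-e^{it\Delta}u_+$ satisfies
\begin{equation}\label{eq.two}
y(t)=i\int_0^\infty e^{-i\tau\Delta}g(t+\tau)\,d\tau
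=e^{it\Delta}y(0)-i\int_0^te^{i\tau\Delta}g(t-\tau)\,d\tau,
\end{equation}
where the first integral converges weakly.

Let $\chi\in C_0^\infty(\R^2)$ be supported in $\{k\cdot e>0\}$ for some unit
vector $e$, and write $\chi$ also for the multiplier $\chi(-i\nabla)$. For
$\pm x\cdot e\geq0$, $\tau\geq0$ and $k\in\operatorname{supp}\chi$, we have
$|x\pm2\tau k|\geq c(|x|+\tau)$. By non stationary phase, the kernel of
$\chi e^{\mp i\tau\Delta}$ at $(x,x')$ is then $O((|x|+\tau)^{-3})$, for $x'$ in
a bounded set and $|x|+\tau$ large. By density of the compactly supported
functions, $\chi e^{it\Delta}y(0)$ tends to $0$ in $L^2(\{x\cdot e\leq0\})$. Use
the first formula in \eqref{eq.two} on $\{x\cdot e\geq0\}$ and the second one on
$\{x\cdot e\leq0\}$. For large $\varrho$ this gives
\[
\limsup_{t\to+\infty}\|\chi y(t)\|_{L^2(|x|>\varrho)}\leq C_\chi\,\varrho^{-1}.
\]
By a partition of unity, the same holds for every
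$\chi\in C_0^\infty(\R^2\setminus\{0\})$.

If $v(t_k)\rightharpoonup v_\infty$, then $y(t_k)\rightharpoonup v_\infty$ too.
Rellich's theorem and the last bound show that $\chi(y(t_k)-v_\infty)\to0$ in
$L^2(\R^2)$. The sequence is bounded in $H^1$, so its very low and very high
frequencies are uniformly small in $\dot H^s$ for $0<s<1$. The claim follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr.limit}]
The translates $u(t_k+\cdot)$ are bounded in $H^1$ and uniformly Lipschitz in
$\cH^{-1}$. By Ascoli's theorem, a subsequence converges weakly in $H^1$ at every
time. The traces converge in every $L^r(\Gamma)$, $r<\infty$, so the limit
$u_\infty$ solves \eqref{eq.weak} on $\R$.

Apply Lemma~\ref{le.free}-1) to $v=\theta u$. Free waves tend weakly to zero, so
$h(t_k+t)$ converges boundedly to $\langle u_\infty(t),\varphi\rangle$. Hence
$\langle\chi(D)u_\infty,\varphi\rangle=0$ for all such $\varphi$ and all
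$\chi\in C_0^\infty((-\infty,0))$. The restriction of $u_\infty$ to
$\{|x|>r_0\}$ thus has its spectrum in $[0,\infty)$, and (H) concludes.
\end{proof}

\end{document}
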